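\documentclass{amsart}

\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\title{A $q$-Selberg sum with exponent eight, Cauchy determinants, and a critical lattice gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bmm}{\mathbf{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\begin{abstract}
The $q$-Selberg integral of Kim and Okada contains the $m$th power of the Vandermonde product. At a root of unity it turns into Gaudin's lattice Coulomb gas. At half filling this gas has been solved for $m=1,2,4$, and it is predicted to freeze at $m=8$. Here the case $m=8$ is solved exactly. All correlation functions are expressed by determinants whose size does not depend on the number of particles. The crystalline order is shown to decay with the irrational exponent $3-2\sqrt2$ and to have an explicit conformally covariant scaling limit. The central limit theorem of random matrix theory is shown to fail: linear statistics converge to non-Gaussian laws given by block Toeplitz determinants.
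\end{abstract}

\maketitle

\section{Introduction}

Selberg \cite{Selberg} proved that the integral
\[
\int_{[0,1]^n}\prod_{i=1}^n x_i^{r}(1-x_i)^{s}\prod_{1\le i<j\le n}|x_j-x_i|^m\,dx
\]
is a product of gamma functions for every $m>0$. Kim and Okada \cite{KO} studied the Jackson integral with the same interaction $|x_j-x_i|^m$, and showed that it counts Young books with $m$ pages by major index. For $s=0$ their integral is an explicit multiple of the Schur function series
\begin{equation}\label{eq:KO}
\sum_{\ell(\lambda)\le n}q^{(r+1)|\lambda|}\,s_\lambda(1,q,\dots,q^{n-1})^m .
\end{equation}
They summed it for $m=1$ and $m=2$ by the Littlewood and Cauchy identities. For larger $m$ such discrete sums are far less tractable than Selberg's integral. For this reason the theory of discrete $\beta$-ensembles replaces the power by a ratio of gamma functions, see \cite[Section~1.2]{BGG}.

The difference is easiest to see at a root of unity. Let $L=2n$ and $q=e^{2\pi\ii/L}$. The nodes $q^x$ of the Jackson integral are now periodic. One period of \eqref{eq:KO} is the sum over $\lambda\subset(n^n)$, that is, over the $n$-subsets $S=\{\lambda_i+n-i\}$ of $\Lambda=\{0,1,\dots,L-1\}$. The absolute values of the summands define the probability measure
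\begin{equation}\label{eq:gas}
\mathbb{P}(S)\ \propto\ |s_\lambda(1,q,\dots,q^{n-1})|^m\ \propto\prod_{x,y\in S,\ x<y}|q^x-q^y|^m .
\end{equation}
This is the lattice Coulomb gas of Gaudin \cite{Gaudin} at half filling. Put $\xi_x=1$ for $x\in S$ and $\xi_x=-1$ otherwise, and let $\sigma_x=(-1)^x\xi_x$. The variables $\sigma_x$ are constant on the two crystals, in which every other site is occupied.

For $m=1,2,4$ the gas was solved by Gaudin \cite{Gaudin} and by Mehta and Mehta \cite{MM}. Narayan and Shastry \cite{NS} predicted that it freezes at $m=8$. St\'ephan, Misguich and Pasquier \cite{SMP} found the same transition, at R\'enyi index $m/2=4$, in the entropy of the XX spin chain. In these predictions $\E[\sigma_0\sigma_r]$ has a positive limit for $m>8$, while for $m<8$
\begin{equation}\label{eq:fluid}
\E[\xi_0\xi_r]\approx \mathrm{const}\cdot\frac{(-1)^r}{r^{4/m}}-\frac{4}{m\pi^2r^2},
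\end{equation}
as in the continuous gas. At $m=8$ the effect of the lattice is marginal, and these arguments do not determine the exponents. The normalizing constant at $m=8$ follows from a known identity (see Remark~\ref{rem:Z}). To our knowledge the correlations have not been determined, even heuristically.

In this paper we solve the model at $m=8$. From now on $\E$ refers to \eqref{eq:gas} with $m=8$. Correlations of odd order vanish by the symmetry $\xi\mapsto-\xi$. Let
\[
d(z)=\frac L\pi\sin\frac{\pi z}{L},\qquad c_*=-\frac{\sin(\sqrt2\,\pi)}{2\sqrt2\,\pi^3}.
\]

\begin{thm}\label{thm:exact}
Let $k\ge1$, let $0\le x_1<\dots<x_{2k}<L$ be integers, and put $x_{2k+1}=x_1+L$. Then
\begin{multline}\label{eq:exact}
\E[\sigma_{x_1}\cdots\sigma_{x_{2k}}]
=\frac{c_*^k}{2}\sum_{\ve}\ \prod_{1\le i<j\le 2k}d(x_j-x_i)^{2\ve_i\ve_j-\sqrt2(\ve_i+\ve_j)}\\
\times\det\left(\int_{x_i}^{x_{i+1}}\frac{\sin\pi z}{d(z-x_b)}\prod_{j=1}^{2k}|d(z-x_j)|^{\sqrt2\,\ve_j}\,dz\right)_{1\le i,b\le 2k},
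\end{multline}
where $\ve$ runs over the vectors in $\{\pm1\}^{2k}$ with sum $0$. The integrals are defined by analytic continuation in the exponents.
\end{thm}

The left hand side is an average of integer powers, so the exponent $\sqrt2$ is unexpected. It survives in the asymptotics. Put
\[
\eta=3-2\sqrt2=0.1715\ldots,\qquad B=\frac{\pi^{2\sqrt2-2}}{2\,\Gamma(1+\sqrt2)^2},\qquad
\mu=\sin^2\frac{\pi}{\sqrt2}=0.633\ldots .
\]

\begin{thm}\label{thm:two}
As $L\to\infty$, the periodic sequence $(\xi_x)$ converges in distribution to a stationary process on $\Z$. Uniformly in $L$ and $0<r<L$, we have
\begin{equation}\label{eq:two}
\E[\xi_0\xi_r]=\frac{(-1)^rB}{d(r)^{\eta}}-\frac{\mu}{2\pi^2d(r)^2}+O\big(d(r)^{-2-\eta}\big),
\end{equation}
and, for $r\le L/2$,
\begin{equation}\label{eq:number}
\Var\,|S\cap[0,r)|=\frac{\mu}{4\pi^2}\log r+O(1).
\end{equation}
\end{thm}

Thus the gas is not a crystal. Neither is it the fluid \eqref{eq:fluid}, which would have $\eta=1/2$ and $\mu=1$. The next theorem gives the full scaling limit of the order parameter.

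\begin{thm}\label{thm:scaling}
If $x_j/L\to t_j$, where $0\le t_1<\dots<t_{2k}<1$, then
\begin{equation}\label{eq:scaling}
L^{k\eta}\,\E[\sigma_{x_1}\cdots\sigma_{x_{2k}}]\longrightarrow
\Psi(t)=B^k\prod_{1\le i<j\le2k}\left(\frac{\sin\pi(t_j-t_i)}{\pi}\right)^{(-1)^{j-i}\eta}.
\end{equation}
For every real continuous function $f$ on $[0,1]$, the random variable $L^{\eta/2-1}\sum_xf(x/L)\sigma_x$ converges in distribution. The limit is the unique symmetric law whose moment of order $2k$ is
\[
(2k)!\int_{t_1<\dots<t_{2k}}f(t_1)\cdots f(t_{2k})\Psi(t)\,dt .
\]
\end{thm}

The functions $\Psi$ are covariant of weight $\eta/2$ under the M\"obius group of the circle. They have the form of the weights of the Anderson--Yuval gas \cite{AY}.

Finally we consider linear statistics. Let $f(\theta)=\sum_{j\ne0}f_je^{\ii j\theta}$ be a real trigonometric polynomial. Write $f_+$ and $f_-$ for its parts with $j>0$ and $j<0$, and put $\|f\|^2=\sum_{j>0}j|f_j|^2$. For the continuous gas with exponent $m$, Johansson \cite{Johansson} proved that the sum of $f$ over the particles is asymptotically Gaussian with variance $4\|f\|^2/m$. Let $T(g)$ denote the block Toeplitz operator with symbol $g$, and put
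\[
X_\vartheta=\begin{pmatrix}0&e^{\ii\vartheta}\\ e^{-\ii\vartheta}&0\end{pmatrix},\qquad
g_t=\exp\Big(\frac{tf_+}{4}X_0\Big)\exp\Big(-\frac{tf_-}{4}X_{\sqrt2\pi}\Big).
\]

\begin{thm}\label{thm:linear}
The sum $\sum_{x\in S}f(2\pi x/L)$ converges in distribution, with all moments, to a random variable $Y_f$ such that
\begin{equation}\label{eq:linear}
\E\,e^{tY_f}=e^{t^2\|f\|^2/8}\,\det\big(T(g_t)T(g_t^{-1})\big)\qquad(t\in\C).
\end{equation}
The variance of $Y_f$ is $\mu\|f\|^2/2$. For $f=2\cos\theta$ the fourth cumulant of $Y_f$ is $\frac3{16}\sin^2(\sqrt2\pi)$, so $Y_f$ is not Gaussian.
\end{thm}

The determinant in \eqref{eq:linear} is the constant in Widom's limit theorem \cite{Widom}. Our results show that $m=8$ is a critical point and describe it. They do not prove the predicted behavior for $m\ne8$.

The proofs rest on a hidden $\mathfrak{sl}_2$ symmetry. The idea comes from Callan, Klebanov, Ludwig and Maldacena \cite{CKLM} and from Polchinski and Thorlacius \cite{PT}, who used this symmetry to solve the marginal boundary sine-Gordon field theory. That theory has a free parameter, a rotation angle. We show that the symmetry can be applied exactly in the finite lattice model, and that the lattice selects the angle $\sqrt2\pi$.

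Here is an outline of the paper. Section~\ref{sec:cauchy} derives the symmetry from the Cauchy determinant and writes the correlations as large determinants. Section~\ref{sec:eval} evaluates these determinants and proves Theorem~\ref{thm:exact}. Section~\ref{sec:asym} contains the proofs of Theorems~\ref{thm:two} and~\ref{thm:scaling}, and Section~\ref{sec:linear} that of Theorem~\ref{thm:linear}.

\section{Cauchy determinants and the eighth power}\label{sec:cauchy}

In this section the nodes are arbitrary. Let $d(z)=\sin(cz)/c$ for any $c\in\C\setminus\{0\}$, and let $(z_i)_{i\in I}$ be finitely many points with $d(z_i-z_j)\ne0$ for $i\ne j$. Define the skew-symmetric matrix $C$ by $C_{ij}=1/d(z_i-z_j)$ and $C_{ii}=0$. A subscript $J$ on a matrix denotes the principal submatrix, and $C_{P,M}$ is the submatrix with rows $P$ and columns $M$.

For $J\subset I$ let $\EE(J)$ be the set of $\ve\in\{\pm1\}^J$ with sum $0$. For $\ve\in\EE(J)$ put
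\[
w(\ve)=\prod_{i<j}d(z_i-z_j)^{2\ve_i\ve_j},\qquad
v_\ve(z)=\sum_{j\in J}\ve_j\frac{d'(z-z_j)}{d(z-z_j)} .
\]
When a function is added to a matrix, it stands for the diagonal matrix of its values at the points $z_i$. The Cauchy determinant is
\begin{equation}\label{eq:cauchy}
\det\left(\frac1{d(p_i-m_j)}\right)=\frac{\prod_{i<j}d(p_i-p_j)\,d(m_j-m_i)}{\prod_{i,j}d(p_i-m_j)} .
\end{equation}
Hence $w(\ve)=(\det C_{P,M})^2$, where $P$ and $M$ are the sets on which $\ve$ equals $+1$ and $-1$.

For $U\subset I$ and a function $y$, define
\[
W_U(\gamma;y)=\sum\ \prod_{\{i,j\}\text{ matched}}\gamma\,C_{ij}^2\prod_{i\text{ unmatched}}y(z_i),
\]
where the sum is over all partial matchings of $U$. The following confluent form of \eqref{eq:cauchy} is classical.

\begin{lem}\label{lem:confluent}
Let $\ve$, $P$, $M$ be as above, and let $U$ be disjoint from $J$. List $U$ last, in the same order for rows and columns. Then
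\begin{equation}\label{eq:confluent}
\det C_{P\cup U,M\cup U}=\det C_{P,M}\cdot W_U(1;v_\ve).
\end{equation}
Moreover, for any function $y$,
\begin{equation}\label{eq:Wdet}
W_U(2;2y)=2^{|U|/2}\det(C+\sqrt2\,y)_U .
\end{equation}
\end{lem}

\begin{proof}
Apply \eqref{eq:cauchy} with the column points $z_i$, $i\in U$, moved to $z_i-\delta_i$. Take the constant term in each $\delta_i$. Since $1/d$ is odd, the left hand side gives $\det C_{P\cup U,M\cup U}$.

The right hand side is $\det C_{P,M}\prod_{i\in U}\delta_i^{-1}$ times a power series. Since $(\log d)''=-1/d^2$, this series is congruent modulo all $\delta_i^2$ to
\[
\prod_{i\in U}\big(1+\delta_iv_\ve(z_i)\big)\prod_{\{i,j\}\subset U}\big(1+\delta_i\delta_jC_{ij}^2\big).
\]
This proves \eqref{eq:confluent}. For $J=\emptyset$ we obtain $\det C_U=W_U(1;0)$. Expanding in principal minors gives $\det(C+y)_U=W_U(1;y)$, and \eqref{eq:Wdet} follows by homogeneity.
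\end{proof}

Given $2\times2$ matrices $(N_i)_{i\in I}$, put
\begin{equation}\label{eq:F}
F(N)=\sum_{\pi\in\mathfrak{S}_I}\sgn(\pi)\prod_{i\in I}C_{i\pi(i)}\prod_{\text{cycles }(i,\pi(i),\dots)}\tr\big(N_iN_{\pi(i)}\cdots\big).
\end{equation}
This is a correlation function of $\mathfrak{sl}_2$ currents at level one, in the form given by Frenkel and Zhu \cite{FZ}. We only need two evident facts: $F$ is multilinear, and $F$ is invariant under simultaneous conjugation. Let $E_{ij}$ be the matrix units, and put
\[
H=E_{22}-E_{11},\qquad X=E_{12}+E_{21},\qquad Y=E_{12}-E_{21}.
\]

\begin{lem}\label{lem:F}
Let $I=P\sqcup M\sqcup U$. Let $N_i$ be $E_{12}$ on $P$, $E_{21}$ on $M$, and $H$ on $U$. Then $F(N)=0$ if $|P|\ne|M|$. Otherwise $F(N)=w(\ve)W_U(2;2v_\ve)$, where $\ve=1$ on $P$ and $\ve=-1$ on $M$.
\end{lem}

\begin{proof}
Split $U=U_1\sqcup U_2$, and first place $E_{11}$ on $U_1$ and $E_{22}$ on $U_2$. The product of traces is $1$ if $\pi$ maps $P\cup U_2$ onto $M\cup U_2$ and $M\cup U_1$ onto $P\cup U_1$. Otherwise it is $0$. So we need $|P|=|M|$, and then \eqref{eq:F} equals
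\[
(-1)^{|P|}\det C_{P\cup U_2,M\cup U_2}\det C_{M\cup U_1,P\cup U_1}
=w(\ve)\,W_{U_2}(1;v_\ve)\,W_{U_1}(1;-v_\ve)
\]
by \eqref{eq:confluent}. Multiplying by $(-1)^{|U_1|}$ changes the last factor to $W_{U_1}(1;v_\ve)$. The sum over all splittings gives each matched pair and each unmatched point two choices, so it equals $w(\ve)W_U(2;2v_\ve)$.
\end{proof}

\begin{prop}\label{prop:rotation}
Let $\Lambda\subset I$ have $2n$ elements. If $A\subset\Lambda$ has $2k$ elements, then
\begin{equation}\label{eq:rot1}
\sum_{\xi\in\EE(\Lambda)}w(\xi)\prod_{x\in A}\xi_x
=(-1)^k2^{n-k}\sum_{\ve\in\EE(A)}w(\ve)\det(C+\sqrt2\,v_\ve)_{\Lambda\setminus A}.
\end{equation}
In particular $\sum_\xi w(\xi)=2^n\det C_\Lambda$. If $J$ is disjoint from $\Lambda$, then
\begin{equation}\label{eq:rot2}
\sum_{\xi\in\EE(\Lambda)}w(\xi)\,W_J(2;2v_\xi)
=2^n\sum_{\ve\in\EE(J)}w(\ve)\det(C+\sqrt2\,v_\ve)_\Lambda .
\end{equation}
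\end{prop}

\begin{proof}
Conjugation by $H+X$ interchanges $H$ and $X$, and sends $Y$ to $-Y$. By Lemma~\ref{lem:F}, the left hand side of \eqref{eq:rot1} is $F$ with $Y$ on $A$ and $X$ on $\Lambda\setminus A$. It therefore equals $F$ with $Y$ on $A$ and $H$ on $\Lambda\setminus A$. By Lemma~\ref{lem:F} and \eqref{eq:Wdet}, this is the right hand side.

In the same way, the left hand side of \eqref{eq:rot2} is $F$ with $X$ on $\Lambda$ and $H$ on $J$. The right hand side is $F$ with $H$ on $\Lambda$ and $X$ on $J$.
\end{proof}

For the gas \eqref{eq:gas} we take $c=\pi/L$ and $z_x=x$. We have
\[
8\cdot 1_{x\in S}1_{y\in S}=2(1+\xi_x+\xi_y+\xi_x\xi_y),
\]
and $\prod_{y\ne x}|d(x-y)|$ does not depend on $x$. Hence $\mathbb{P}(S)$ is proportional to $w(\xi)$ when $m=8$, and Proposition~\ref{prop:rotation} computes expectations.

\begin{remark}\label{rem:Z}
The case $A=\emptyset$ of \eqref{eq:rot1} is not new. By Thomae's formula it amounts to the vanishing of Schottky's form on the hyperelliptic locus, see Poor \cite{Poor}. For recent work on such sums at roots of unity see \cite{KR}. With $c=\frac{\ii}{2}\log q$ and $0<q<1$, it gives an eighth-degree companion of the evaluations in \cite{KO}:
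\[
\sum_{\lambda\subset(n^n)}q^{-4(n-1)|\lambda|}\,s_\lambda(1,\dots,q^{n-1})^4\,s_{\lambda'}(1,\dots,q^{n-1})^4
=\frac{2^n\det C_\Lambda}{(\det C_{P,M})^2},
\]
where $P=\{0,\dots,n-1\}$ and $M=\{n,\dots,2n-1\}$.
\end{remark}

\section{Evaluation of the determinants}\label{sec:eval}

In this section we reduce the determinants in \eqref{eq:rot1} to size $2k$. Here $d(z)=\frac L\pi\sin\frac{\pi z}L$ and $C=C_\Lambda$.

For $\kappa\in\Z+\frac12$ let $\phi_\kappa(z)=e^{2\pi\ii\kappa z/L}$, so that $\phi_\kappa(z+L)=-\phi_\kappa(z)$. Let $\TT_l$ be the span of the $2l$ functions $\phi_\kappa$ with $|\kappa|<l$. The functions
\[
K_y(z)=\frac1L\sum_{|\kappa|<n}\phi_\kappa(z-y)=\frac{\sin\pi(z-y)}{\pi\,d(z-y)}\qquad(y\in\Lambda)
\]
form a basis of $\TT_n$, and $K_y(x)=\delta_{xy}$ for $x\in\Lambda$. Moreover
\begin{equation}\label{eq:deriv}
K_y'(x)=(-1)^{x-y}C_{xy}.
\end{equation}
So, up to conjugation by a diagonal matrix of signs, $C$ is the matrix of $\partial=d/dz$ on $\TT_n$; compare \cite{CP}.

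Fix $A=\{x_1<\dots<x_{2k}\}$, $\ve\in\EE(A)$, and a real number $a$ with $|a|<1$. Write $v=v_\ve$ and $a_j=a\ve_j$, and put
\[
u(z)=\prod_j|d(z-x_j)|^{a_j},\qquad u_j=\prod_{b\ne j}|d(x_j-x_b)|^{a_b},\qquad
I_i(f)=\int_{x_i}^{x_{i+1}}u(z)f(z)\,dz .
\]
Near $x_j$ we have $u(x_j+t)=u_j|t|^{a_j}h_j(t)$, where
\[
h_j(t)=\left(\frac{d(t)}t\right)^{a_j}\prod_{b\ne j}\left(\frac{d(x_j-x_b+t)}{d(x_j-x_b)}\right)^{a_b}
\]
is holomorphic for $|\mathrm{Re}\,t|<1$ and $h_j(0)=1$. The restriction of $u$ to $(x_i,x_{i+1})$ extends holomorphically to the vertical strip over this interval. For $y>0$ its boundary values at $x_i\pm\ii y$ and $x_{i+1}\pm\ii y$ are
\begin{equation}\label{eq:boundary}
u_i\,e^{\pm\ii\pi a_i/2}y^{a_i}h_i(\pm\ii y)\qquad\text{and}\qquad
u_{i+1}\,e^{\mp\ii\pi a_{i+1}/2}y^{a_{i+1}}h_{i+1}(\pm\ii y).
\end{equation}

Let $f$ be a finite linear combination of the $\phi_\kappa$ that vanishes on $A$. We use two properties of $f$.
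\begin{enumerate}
\item[(a)] The product $vf$ is again such a combination. Its frequencies lie strictly between the least and the greatest frequency of $f$. Indeed, $f$ cancels the poles of $v$, and $v$ tends to $0$ at $\pm\ii\infty$ because $\sum\ve_j=0$.
\item[(b)] We have $I_i(f'+avf)=0$. Indeed, the integrand is $(uf)'$, and $uf$ vanishes at the end points.
\end{enumerate}

The next evaluation is of the same type as Varchenko's determinant formula \cite{Varchenko}.

\begin{lem}\label{lem:norm}
Let $\ell_1,\dots,\ell_{2k}\in\TT_k$ satisfy $\ell_b(x_j)=\delta_{bj}$. Then
\[
\det\big(I_i(\ell_b')\big)=2\prod_j\Gamma(1+a_j)\,u_j .
\]
\end{lem}

\begin{proof}
For $l\in\Z$ put
\[
D_l=\det\big(I_i(\phi_\kappa')\big)\big/\det\big(\phi_\kappa(x_i)\big),
\]
where the columns are indexed by $\kappa=l+\frac12,\dots,l+2k-\frac12$. The denominator is a Vandermonde determinant, whose absolute value is positive and independent of $l$. The determinant in the lemma is $D_{-k}$.

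Apply (a) and (b) to $f=\phi_{l+k+1/2}\prod_jd(z-x_j)$, whose extreme frequencies are $l+\frac12$ and $l+2k+\frac12$. The identities $f(x_i)=0$ and $I_i(f'+avf)=0$ are linear relations among $2k+1$ consecutive columns of the denominator and of the numerator. By (a), they have the same first coefficient and the same last coefficient, and these are nonzero. Hence $D_{l+1}=D_l$.

Now let $l\to\infty$ and put $\omega=2\pi\kappa/L$. Push the contours to $+\ii\infty$. By \eqref{eq:boundary},
\[
I_i(\phi_\kappa')=-e^{\ii\pi a_i/2}\phi_\kappa(x_i)V_i(\omega)+e^{-\ii\pi a_{i+1}/2}\phi_\kappa(x_{i+1})V_{i+1}(\omega),
\]
where
\[
V_j(\omega)=u_j\,\omega\int_0^\infty y^{a_j}h_j(\ii y)e^{-\omega y}\,dy\ \sim\ u_j\,\Gamma(1+a_j)\,\omega^{-a_j}.
\]
So the matrix in the numerator is a cyclic bidiagonal matrix times $(\phi_\kappa(x_j)V_j(\omega))$. Since $\phi_\kappa(x_{2k+1})=-\phi_\kappa(x_1)$ and $\sum a_j=0$, the first factor has determinant
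\[
\prod_je^{\ii\pi a_j/2}+\prod_je^{-\ii\pi a_j/2}=2.
\]
The $2k$ values of $\omega$ are asymptotic to each other, and their powers cancel because $\sum a_j=0$. Thus $D_l\to2\prod_j\Gamma(1+a_j)u_j$.
\end{proof}

\begin{prop}\label{prop:det}
We have
\begin{equation}\label{eq:det}
\frac{\det(C+av)_{\Lambda\setminus A}}{\det C}
=\frac{\det\big(I_i(K_{x_b})\big)_{1\le i,b\le2k}}{2\prod_j\Gamma(1+a_j)\,u_j}.
\end{equation}
\end{prop}

\begin{proof}
Let $\TT^0$ be the space of $f\in\TT_n$ that vanish on $A$. Then $\TT_n=\TT^0\oplus\TT_k$. Define an operator $R$ on $\TT_n$ by $R=\partial+av$ on $\TT^0$ and $R=\partial$ on $\TT_k$. By (a), $R-\partial$ maps $\TT_l$ into $\TT_{l-1}$ for $l>k$, and it kills $\TT_k$. Since $\partial$ preserves every $\TT_l$, we get $\det R=\det\partial=\det C\ne0$.

Define $\widetilde R$ by $\widetilde R=R$ on $\TT^0$ and $\widetilde RK_{x_b}=K_{x_b}$. In the basis $(K_y)$ this operator is block triangular, and \eqref{eq:deriv} gives $\det\widetilde R=\det(C+av)_{\Lambda\setminus A}$. The operator $R^{-1}\widetilde R$ is the identity on $\TT^0$. Therefore the left hand side of \eqref{eq:det} equals $\det(g_b(x_j))$, where $g_b=R^{-1}K_{x_b}$.

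The component of $g_b$ in $\TT_k$ is $\sum_jg_b(x_j)\ell_j$. Hence, by (b),
\[
I_i(K_{x_b})=I_i(Rg_b)=\sum_jI_i(\ell_j')\,g_b(x_j).
\]
Take determinants and apply Lemma~\ref{lem:norm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The left hand side of \eqref{eq:det} is a polynomial in $a$. The right hand side continues meromorphically, with poles only at integers. So \eqref{eq:det} holds at $a=\sqrt2$. Substitute it into \eqref{eq:rot1}, divide by $2^n\det C$, and use
\[
\prod_j\Gamma(1+a_j)=\Big(\frac{\pi a}{\sin\pi a}\Big)^k,\qquad
\prod_ju_j=\prod_{i<j}d(x_j-x_i)^{a_i+a_j},\qquad
K_{x_b}(z)=\frac{(-1)^{x_b}\sin\pi z}{\pi\,d(z-x_b)} .
\]
The signs $(-1)^{x_b}$ turn $\xi$ into $\sigma$, and we obtain \eqref{eq:exact}.
\end{proof}

\begin{remark}\label{rem:even}
The matrix $C_{\Lambda\setminus A}$ is skew-symmetric of even size, so \eqref{eq:det} is even in $a$. Hence $\ve$ and $-\ve$ contribute equally to \eqref{eq:exact}.
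\end{remark}

\section{Asymptotics of the correlation functions}\label{sec:asym}

In this section $a=\sqrt2$, the integer $k$ is fixed, and $L$ is large. Implied constants depend only on $k$. We begin by splitting each row of the determinant in \eqref{eq:exact} into the contributions of its two end points.

Let $G_{jb}(t)=h_j(t)/d(x_j-x_b+t)$. Define row vectors $\be_j$ and $\bo_j$, with entries indexed by $b$, by
\begin{align*}
\be_j(b)&=\frac\ii2\sin\frac{\pi a_j}2\int_0^\infty y^{a_j}e^{-\pi y}\big(G_{jb}(\ii y)-G_{jb}(-\ii y)\big)\,dy,\\
\bo_j(b)&=\frac12\cos\frac{\pi a_j}2\int_0^\infty y^{a_j}e^{-\pi y}\big(G_{jb}(\ii y)+G_{jb}(-\ii y)\big)\,dy .
\end{align*}
These integrals are again defined by analytic continuation. Explicitly, $\int_0^\infty$ means $(e^{2\pi\ii a_j}-1)^{-1}\int_{\mathcal H}$, where the contour $\mathcal H$ comes from $+\infty$, goes once around the circle $|y|=\frac14$, and returns.

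Put $\langle r\rangle=\max(1,|d(r)|)$. From $|d(x+\ii y)|^2=d(x)^2+(L/\pi)^2\sinh^2(\pi y/L)$ we get, for $r\in\Z$ and $t,t'\in\pm\ii\mathcal H$,
\begin{equation}\label{eq:dbound}
\langle r\rangle=O(|d(r+t)|),\qquad d(r+t),\ d(r+t-t')=O\big(\langle r\rangle\,\mathcal M(t)\mathcal M(t')\big).
\end{equation}
Here $\mathcal M(t)$ denotes a bounded power of $(1+|t|)e^{|t|/L}$, and the factor $\mathcal M(t')$ is omitted in the bound for $d(r+t)$. In particular $h_j(t)=O(\mathcal M(t))$. For large $L$ the factor $e^{-\pi y}$ dominates any such $\mathcal M$.

\begin{lem}\label{lem:rows}
The $i$th row of the determinant in \eqref{eq:exact} is $\bp_i+\bmm_{i+1}$, where
\[
\bp_j=(-1)^{x_j}u_j(\be_j+\bo_j),\qquad \bmm_j=(-1)^{x_j}u_j(\be_j-\bo_j),\qquad \bmm_{2k+1}=-\bmm_1 .
\]
Let $\rho=\min_{i<j}d(x_j-x_i)$. Then, for $b\ne j$,
\begin{equation}\label{eq:entries}
\be_j(j)=\alpha_j+O(\rho^{-2}),\quad \be_j(b)=O(\rho^{-2}),\quad
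\bo_j(j)=O(\rho^{-1}),\quad \bo_j(b)=\frac{\gamma_j+O(\rho^{-2})}{d(x_j-x_b)},
\end{equation}
where $\alpha_j=\pi^{-a_j}\Gamma(a_j)\sin(\pi a_j/2)$ and $\gamma_j=\pi^{-1-a_j}\Gamma(1+a_j)\cos(\pi a_j/2)$.
\end{lem}

\begin{proof}
Treat the $a_j$ as independent variables, at first small and positive. Write $\sin\pi z=(e^{\ii\pi z}-e^{-\ii\pi z})/2\ii$. Push the contour up for the first exponential and down for the second, and use \eqref{eq:boundary}. This gives the first statement, and the last row acquires a sign from $d(z+L)=-d(z)$. The identity persists under analytic continuation to $a_j=\pm\sqrt2$.

The functions $tG_{jj}(t)$ and $d(x_j-x_b)G_{jb}(t)$ equal $1$ at $t=0$. They are holomorphic and bounded for $|t|\le\rho/4$. By Taylor's formula on this disc, and by \eqref{eq:dbound} outside it, each of them has the form
\[
1+\lambda t+O(\rho^{-2}\mathcal M(t))\quad\text{on $\pm\ii\mathcal H$},\qquad\text{with }\lambda=O(\rho^{-1}).
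\]
Separating even and odd parts gives \eqref{eq:entries}.
\end{proof}

The reflection formula for the gamma function gives
\begin{equation}\label{eq:const}
-2c_*\alpha_j\gamma_j=B\quad\text{if $\ve_j=-1$},\qquad\qquad
2c_*\alpha_i\alpha_j=-\frac{\mu}{2\pi^2}\quad\text{if $\ve_i=-\ve_j$}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Fix the sites $x_j$ and let $L\to\infty$. By dominated convergence, $\be_j$ and $\bo_j$ tend to the same integrals with $d(z)=z$. So all correlation functions converge. Rotation invariance makes the limit stationary.

Now take $k=1$, $x_1=0$ and $x_2=r$. By Remark~\ref{rem:even} it suffices to take $\ve=(1,-1)$ and double the result. We have $u_1=d(r)^{-a}$ and $u_2=d(r)^a$. Write $\wedge$ for the determinant of two rows. Lemma~\ref{lem:rows} gives the exact formula
\[
\E[\sigma_0\sigma_r]=\frac{2c_*}{d(r)^2}\Big(u_1^2\,\be_1\wedge\bo_1+u_2^2\,\be_2\wedge\bo_2
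+(-1)^r(\be_1\wedge\be_2+\bo_1\wedge\bo_2)\Big).
\]
By \eqref{eq:entries}, with $\rho=d(r)$,
\begin{gather*}
\be_1\wedge\bo_1=O(\rho^{-1}),\qquad \be_2\wedge\bo_2=-\alpha_2\gamma_2\rho^{-1}+O(\rho^{-3}),\\
\be_1\wedge\be_2=\alpha_1\alpha_2+O(\rho^{-2}),\qquad \bo_1\wedge\bo_2=O(\rho^{-2}).
\end{gather*}
Together with \eqref{eq:const} this proves \eqref{eq:two}. Bounded values of $L$ are absorbed in the error term.

Since $\sum\xi_x=0$, the variance in \eqref{eq:number} equals
\[
-\frac14\sum_{x<r\le y}\E[\xi_x\xi_y]=-\frac14\sum_{j=1}^{L-1}\min(j,r,L-j)\,\E[\xi_0\xi_j].
\]
The second term of \eqref{eq:two} contributes $\frac{\mu}{4\pi^2}\log r+O(1)$, and the error term contributes $O(1)$. The periodic sequence $\min(j,r,L-j)\,d(j)^{-\eta}$, taken to be $0$ at $j=0$, has second differences of bounded total size. So the alternating term contributes $O(1)$, by summing by parts twice.
\end{proof}

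For general $k$ we expand the determinant by multilinearity. Given $\tau\in\{0,1\}^{2k}$, take $\bp_i$ as the $i$th row if $\tau_i=1$, and $\bmm_{i+1}$ otherwise. Let $D(\ve,\tau)$ be the resulting determinant multiplied by $w(\ve)/\prod_ju_j$. Then
\begin{equation}\label{eq:expand}
\E[\sigma_{x_1}\cdots\sigma_{x_{2k}}]=\frac{c_*^k}2\sum_{\ve,\tau}D(\ve,\tau).
\end{equation}
The site $x_j$ supplies $1+\nu_j$ rows, where $\nu_j=\tau_j-\tau_{j-1}$ and $\tau_0=\tau_{2k}$. Put $\chi_j=\sqrt2\,\ve_j+\nu_j$. Then $\sum\chi_j=0$ and $\chi_j^2\ge\eta$, with equality exactly when $\nu_j=-\ve_j$.

\begin{prop}\label{prop:bound}
Let $\rho_j=\min_{b\ne j}|d(x_j-x_b)|$. Then $D(\ve,\tau)=O\big(\prod_j\rho_j^{-\chi_j^2/2}\big)$. In particular,
\begin{equation}\label{eq:bound}
\E[\sigma_{x_1}\cdots\sigma_{x_{2k}}]=O\Big(\prod_j\rho_j^{-\eta/2}\Big).
\end{equation}
\end{prop}

\begin{proof}
Suppose that the $i$th row comes from the site $x_{j(i)}$. Pull the integrals over $\mathcal H$ out of the determinant. What remains is the Cauchy determinant $\det(1/d(z_i-x_b))$, where $z_i=x_{j(i)}+t_i$ and $t_i\in\pm\ii\mathcal H$. By \eqref{eq:cauchy} and \eqref{eq:dbound}, it is at most a constant times
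\[
\prod_i\mathcal M(t_i)\prod_{i<j}d(x_j-x_i)^{(1+\nu_i)(1+\nu_j)+1-(1+\nu_i)-(1+\nu_j)} .
\]
The exponent equals $\nu_i\nu_j$. The other factors of $D(\ve,\tau)$ are
\[
w(\ve)\prod_ju_j^{\nu_j}=\prod_{i<j}d(x_j-x_i)^{2\ve_i\ve_j+\sqrt2(\nu_i\ve_j+\nu_j\ve_i)} .
\]
Hence $D(\ve,\tau)=O\big(\prod_{i<j}d(x_j-x_i)^{\chi_i\chi_j}\big)$.

We finish with Onsager's argument \cite{Onsager}. The numbers $d(x_j-x_i)$ are the distances between points of a circle of circumference $L$ in the plane. Spread a charge $\chi_j$ uniformly on the circle of radius $\rho_j/2$ about the $j$th point. The enclosed discs do not overlap, and the logarithmic energy of a neutral charge distribution is nonnegative. This says that
\[
\prod_{i<j}d(x_j-x_i)^{\chi_i\chi_j}\le\prod_j(\rho_j/2)^{-\chi_j^2/2}.
\]
Since $\rho_j\ge2/\pi$, the bound \eqref{eq:bound} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scaling}]
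Here every $\rho_j$ is of order $L$. By Proposition~\ref{prop:bound}, $D(\ve,\tau)=o(L^{-k\eta})$ unless $\nu=-\ve$. The nonzero entries of $\nu$ alternate in sign. So only the two alternating vectors $\ve$ contribute, each with one $\tau$, and by Remark~\ref{rem:even} they contribute equally.

Take $\ve_j=-1$ for even $j$. The rows are then $\bmm_2,\bp_2,\bmm_4,\bp_4,\dots$. We have $\bmm_j\wedge\bp_j=-2u_j^2\,\bo_j\wedge\be_j$. By \eqref{eq:entries}, the determinant is
\[
(1+o(1))\prod_{j\text{ even}}(-2\alpha_j\gamma_ju_j^2)\cdot\det\left(\frac1{d(x_{2i}-x_{2j-1})}\right)_{1\le i,j\le k}.
\]
By \eqref{eq:cauchy}, the last determinant equals $\prod_{i<j}d(x_j-x_i)^{\ve_i\ve_j}$. Also
\[
w(\ve)\prod_ju_j^{-\ve_j}=\prod_{i<j}d(x_j-x_i)^{(2-2\sqrt2)\ve_i\ve_j}.
\]
The exponents add up to $\eta\,\ve_i\ve_j$. Now \eqref{eq:const} and \eqref{eq:expand} give \eqref{eq:scaling}.

Next we prove convergence of moments. We claim that
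\[
L^{-2k}\sum\prod_j(\rho_j/L)^{-\eta}=O(1),
\]
where the sum is over distinct sites. Join each site to its nearest neighbor, breaking ties by a fixed order on pairs. We get a forest in which each edge arises at most twice. Since $2\eta<1$, the sum $L^{-1}\sum_{x\ne0}(|d(x)|/L)^{-2\eta}$ is bounded. Summing over the leaves one at a time proves the claim.

By \eqref{eq:bound}, the left hand side of \eqref{eq:scaling}, viewed as a step function of $t$, is therefore bounded in $L^2$. So we may integrate the limit. In the terms with repeated sites we cancel $\sigma_x^2=1$. A term with $l\ge1$ canceled pairs is controlled by a correlation of order $2k-2l$, and such terms contribute $O(L^{-l(1-\eta)})$. Thus the moments converge to the stated values.

Finally, $\Psi/B^k$ is the $\eta$th power of a $k\times k$ Cauchy determinant. Since $\eta<1$, it is at most
\[
\sum_{\pi'\in\mathfrak S_k}\prod_i\left|\frac{\sin\pi(t_{2i}-t_{2\pi'(i)-1})}{\pi}\right|^{-\eta}.
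\]
This bound is symmetric in the even variables and in the odd variables. So its integral over the ordered simplex is at most $k!\,C_0^k/k!^2$ for a constant $C_0$. The limiting moments are at most $(2k)!\,C_1^k/k!$ for some $C_1$ depending on $f$, and hence they determine the law.
\end{proof}

\section{Linear statistics and block Toeplitz determinants}\label{sec:linear}

In this section we apply \eqref{eq:rot2}. It is convenient to rescale, so we now take $d(\theta)=2\sin(\theta/2)$ and the nodes $\theta_x=2\pi x/L$. We write $\vartheta=\sqrt2\pi$.

\begin{lem}\label{lem:cosh}
For a continuous function $y$ on $[0,2\pi]$, we have
\[
\frac{\det(C+y)_\Lambda}{\det C_\Lambda}\longrightarrow\cosh\Big(\frac12\int_0^{2\pi}y(\theta)\,d\theta\Big),
\]
uniformly on compact families of functions.
\end{lem}

\begin{proof}
By \eqref{eq:deriv} we may replace $C_\Lambda$ by the matrix of $d/d\theta$. The inverse of that matrix has entries $\frac{2\pi}LS_n(\theta_x-\theta_{x'})$, where
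\[
S_n(\theta)=\frac1\pi\sum_{\kappa=1/2}^{n-1/2}\frac{\sin\kappa\theta}\kappa .
\]
These are the partial sums of the Fourier series of a square wave. They are uniformly bounded, and they tend to $\frac12\sgn\theta$ locally uniformly for $0<|\theta|<2\pi$. The ratio in the lemma equals
\[
\sum_{U\subset\Lambda}\ \prod_{x\in U}\frac{2\pi\,y(\theta_x)}L\cdot\det\big(S_n(\theta_x-\theta_{x'})\big)_{x,x'\in U}.
\]
The $l\times l$ determinant $\det(\sgn(i-j))$ is $1$ for even $l$ and $0$ for odd $l$. So the terms with $|U|=l$ tend to $(\frac12\int y)^l/l!$ for even $l$, and to $0$ for odd $l$. Hadamard's inequality bounds them by $C_0^l\,l^{l/2}/l!$, which justifies passing to the limit.
\end{proof}

\begin{prop}\label{prop:limit}
Let $\zeta_1,\dots,\zeta_l$ be nonreal points, distinct modulo $2\pi$, indexed by $J$. Put $N_i=X_0$ if $\mathrm{Im}\,\zeta_i<0$, and $N_i=X_\vartheta$ if $\mathrm{Im}\,\zeta_i>0$. Then, locally uniformly in the points,
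\begin{equation}\label{eq:limit}
\E\,W_J(2;2v_\xi)\longrightarrow F(N).
\end{equation}
\end{prop}

\begin{proof}
For $\ve\in\EE(J)$ let $Q(\ve)$ be the sum of the $\ve_i$ with $\mathrm{Im}\,\zeta_i>0$. Then $\int_0^{2\pi}v_\ve=2\pi\ii\,Q(\ve)$. By \eqref{eq:rot2} and Lemma~\ref{lem:cosh}, the left hand side of \eqref{eq:limit} tends to
\[
\sum_\ve w(\ve)\cos(\vartheta Q(\ve))=\sum_\ve w(\ve)e^{\ii\vartheta Q(\ve)} .
\]
This equals $F(N)$ by Lemma~\ref{lem:F}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Choose horizontal contours of length $2\pi$ with
\[
\mathrm{Im}\,\zeta_1<\dots<\mathrm{Im}\,\zeta_j<0<\mathrm{Im}\,\zeta_{j+1}<\dots<\mathrm{Im}\,\zeta_l .
\]
Integrate \eqref{eq:limit} against $\frac14f_+(\zeta_i)\frac{d\zeta_i}{2\pi\ii}$ for $i\le j$, and against $-\frac14f_-(\zeta_i)\frac{d\zeta_i}{2\pi\ii}$ for $i>j$. Multiply by $t^l/(j!\,(l-j)!)$ and sum over $j$ and $l$. We compute both sides as formal power series in $t$.

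On the left, put $p_b=\frac12\sum_x\xi_xe^{\ii b\theta_x}$. Then
\[
2v_\xi(\zeta)=4\ii\sum_{b>0}p_be^{-\ii b\zeta}\quad(\mathrm{Im}\,\zeta<0),\qquad
2v_\xi(\zeta)=-4\ii\sum_{b>0}p_{-b}e^{\ii b\zeta}\quad(\mathrm{Im}\,\zeta>0).
\]
So an unmatched point gives $\sum_{b>0}f_bp_b$ or $\sum_{b>0}f_{-b}p_{-b}$. For large $L$ these two sums add up to $\sum_{x\in S}f(\theta_x)$. For $\mathrm{Im}\,\zeta<\mathrm{Im}\,\zeta'$ we have $d(\zeta-\zeta')^{-2}=-\sum_{b>0}b\,e^{\ii b(\zeta'-\zeta)}$. So a matched pair gives $0$ if its points lie on the same side of the real axis, and $-\|f\|^2/8$ otherwise. Hence the left hand side becomes
\begin{equation}\label{eq:left}
e^{-t^2\|f\|^2/8}\ \E\exp\Big(t\sum_{x\in S}f(\theta_x)\Big).
\end{equation}

On the right, consider $\C^2$-valued functions with frequencies $\kappa\in\Z+\frac12$. Let $\Pi$ be the projection onto $\kappa>0$. Let $M_i$ be multiplication by $\frac14f_+X_0$ for $i\le j$, and by $-\frac14f_-X_\vartheta$ for $i>j$. We have
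\[
\frac1{\ii\,d(\theta)}=\sum_{\kappa<0}e^{\ii\kappa\theta}\quad(\mathrm{Im}\,\theta<0),\qquad
\frac1{\ii\,d(\theta)}=-\sum_{\kappa>0}e^{\ii\kappa\theta}\quad(\mathrm{Im}\,\theta>0).
\]
Thus a cycle $(i,i',i'',\dots)$ of length at least $2$ in \eqref{eq:F} integrates to
\[
\tr(M_i\Pi_{ii'}M_{i'}\Pi_{i'i''}\cdots),\qquad \Pi_{ii'}=1_{i<i'}-\Pi .
\]
Each such product contains both $\Pi$ and $1-\Pi$, and the $M_i$ are banded. So, for fixed $l$, we may truncate to a large finite range of $\kappa$. After truncation, a fixed point also gives the correct value $-\tr(M_i\Pi)=0$. The sum over permutations is then the coefficient of $t_1\cdots t_l$ in
\[
\det\big(\delta_{ii'}+t_iM_i\Pi_{ii'}\big)_{1\le i,i'\le l}
=\det\nolimits_{\mathrm{ran}\,\Pi}\big(\Pi(1-t_1M_1)\cdots(1-t_lM_l)\Pi\big).
\]
This identity is a form of Wick's theorem. To prove it, factor out the unipotent matrix $(\delta_{ii'}+1_{i<i'}t_iM_i)$ and use $\det(1+UV)=\det(1+VU)$. Conjugation by $H$ changes every $M_i$ to $-M_i$, so the minus signs may be dropped.

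Put $\mathsf A=\frac t4f_+X_0$ and $\mathsf B=-\frac t4f_-X_\vartheta$. Summing over $j$ and $l$, we obtain the Taylor coefficients of $\det(\Pi e^{\mathsf A}e^{\mathsf B}\Pi)$. The truncated operators $\Pi e^{\mathsf A}\Pi$ and $\Pi e^{\mathsf B}\Pi$ are unipotent on the range of $\Pi$, with inverses $\Pi e^{-\mathsf A}\Pi$ and $\Pi e^{-\mathsf B}\Pi$. So the determinant equals
\begin{equation}\label{eq:right}
\det(1+UV),\qquad U=\Pi e^{-\mathsf A}\Pi e^{\mathsf A}(1-\Pi),\quad V=(1-\Pi)e^{\mathsf B}\Pi e^{-\mathsf B}\Pi .
\end{equation}
Each Taylor coefficient of \eqref{eq:right} is independent of a sufficiently large truncation. Without truncation, $U$ and $V$ are Hilbert--Schmidt operators depending holomorphically on $t$. Hence \eqref{eq:right} is an entire function. Moreover $1+UV=T(e^{-\mathsf A})T(g_t)T(e^{-\mathsf B})$, and conjugation by $T(e^{\mathsf A})$ turns this operator into $T(g_t)T(g_t^{-1})$.

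Comparing \eqref{eq:left} with \eqref{eq:right}, we see that all moments converge to those prescribed by \eqref{eq:linear}. Their exponential generating function is entire, so they determine the law, and convergence in distribution follows.

To second order, the logarithm of \eqref{eq:right} is $\tr(\Pi\mathsf A(1-\Pi)\mathsf B)=-t^2\|f\|^2\cos\vartheta/8$. Thus the variance is $\|f\|^2(1-\cos\vartheta)/4=\mu\|f\|^2/2$.

For $f=2\cos\theta$ put $\alpha=tX_0/4$ and $\beta=-tX_\vartheta/4$, and index the blocks by $|\kappa|-\frac12$. Then
\[
U_{00}=\alpha,\quad U_{01}=-U_{10}=\alpha^2/2,\qquad V_{00}=\beta,\quad V_{10}=-V_{01}=\beta^2/2,
\]
and all other blocks are $O(t^3)$. Hence
\[
\log\det(1+UV)=\tr\alpha\beta+\tfrac12\tr\alpha^2\beta^2-\tfrac12\tr(\alpha\beta)^2+O(t^6)
=-\frac{t^2\cos\vartheta}8+\frac{t^4\sin^2\vartheta}{128}+O(t^6).
\]
The fourth cumulant is therefore $\frac3{16}\sin^2\vartheta$.
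\end{proof}

\begin{remark}
If the angle $\sqrt2\pi$ in $g_t$ is replaced by $0$, then the right hand side of \eqref{eq:linear} becomes $1$, the value for a crystal. If it is replaced by $\pi$, we get $e^{t^2\|f\|^2/4}$, the value for the continuous gas with $m=8$. The lattice gas lies strictly between these two behaviors.
\end{remark}

\end{document}
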